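\documentclass[10pt,a4paper]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\nb}{\bar n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sd}{Sd}

\begin{document}

\title{Patchwise integer reconstruction of primitives with application to the spectral gap of the Hodge Laplacian under collapse}
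\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound from below the first positive eigenvalue of the Hodge Laplacian, in every degree, on closed $n$-manifolds with sectional curvature at least $-1$. If the injectivity radius is at least $\iota\le\frac12$ and $\cN$ unit balls cover the manifold, the bound is $\iota^{C(n)\cN}$. Hence, under collapse with bounded curvature and diameter, positive eigenvalues decay at most like a power of the volume. The general bound available so far was exponentially small. For $n\ge5$, the exponent is optimal up to the factor $C(n)$. In particular, no power of the volume with an exponent depending only on the dimension is a lower bound, even with a constant depending on the underlying smooth manifold. The main tool is an operator with integer coefficients that reconstructs primitives of cocycles. It is assembled from a partition of unity and compactly supported local solutions, its norm is polynomial in $1/\iota$, and it is exact up to an error whose rank does not depend on $\iota$. A polynomial bound on the torsion in homology follows as well.
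\end{abstract}

\section{Introduction}

Let $M$ be a closed Riemannian $n$-manifold with sectional curvature $\sec\ge-1$, and let $\lambda_k^+(M)$ be the least positive eigenvalue of its Hodge Laplacian on $k$-forms. We prove that
\begin{equation}\label{eq:intro1}
\lambda_k^+(M)\ge \iota^{\,C(n)\cN}\qquad(0\le k\le n),
\end{equation}
where $\iota:=\min\{\inj(M),\frac12\}$ and $\cN$ is the number of unit balls needed to cover $M$. If $|\sec|\le1$ and $\diam(M)\le D$, this gives
\begin{equation}\label{eq:intro2}
\lambda_k^+(M)\ge c(n,D)\Vol(M)^{\alpha},\qquad \alpha=C(n)e^{(n-1)D}.
\end{equation}
The small eigenvalues created by a collapse with bounded curvature and diameter are therefore only polynomially small. For $n\ge5$ and $2\le k\le n-2$, we also show that the exponent in~\eqref{eq:intro1} must grow linearly with $\cN$, and that the exponent in~\eqref{eq:intro2} must grow exponentially with $D$. Along the way, we bound the order of the torsion subgroup of $H_k(M;\Z)$ by $\iota^{-C(n)\cN}$.

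The gluing step of the construction resembles the procedure used by Dong and Ern~\cite{DE} to reconstruct $\boldsymbol H(\mathrm{curl})$-conforming fields in finite element analysis. They cut a field with a partition of unity, repair each piece through local problems with homogeneous boundary conditions, extend by zero, and sum. The constants then see only the patches. Our gluing acts on cochains, with two differences. First, a ball in a collapsed manifold need not have trivial topology, so the local problems are solved only up to an error of bounded rank. Second, every operator has integer coefficients, so the remaining error can be inverted by Cramer's rule. The homogeneous boundary conditions are important here. Compactly supported cochains can be compressed by the outward gradient flow of a distance function, and this flow is Lipschitz under a lower curvature bound alone. We can then pass from the scale $\iota$ to the scale $1$ with a number of assembly steps that depends only on $n$.

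The question of how small $\lambda_k^+$ can be goes back to Colbois and Courtois~\cite{CC90}. They showed by compactness that, with bounded curvature and diameter, it can tend to zero only if the volume does, and that this does happen. Lott~\cite{Lott} described the small eigenvalues when the limit space is smooth. Rates are known for special fibrations. Circle bundles are treated in terms of the Euler class in~\cite{CC00}. For $1$-forms on principal torus bundles over a fixed base, Jammes~\cite{Jam16} proved a lower bound by a multiple of $\Vol(M)^2$, and he raised the question of such a bound in general; see also the survey~\cite{Jam05}. For arbitrary manifolds, Chanillo and Treves~\cite{CT} stated an estimate that would give, with bounded curvature and diameter, a power of $\iota$ whose exponent depends only on $n$. Mantuano~\cite{Man} pointed out that a combinatorial lemma used in its proof is incorrect. She proved instead a bound which, for $|\sec|\le1$ and after rescaling, has the form $\exp(-C\Vol(M)\iota^{-n})$. For a collapsing circle bundle, this is $\exp(-C\iota^{1-n})$. Exponentially small eigenvalues do occur at bounded geometry and large volume~\cite{Rudd}, so an argument that uses only the geometry at the scale $\iota$ cannot give a polynomial bound. To our knowledge, it has remained open whether any polynomial bound holds under collapse. Estimate~\eqref{eq:intro2} answers this positively. Our examples answer the question on $\Vol(M)^2$ negatively, and show that an exponent depending only on $n$ is impossible for $n\ge5$.

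Several ideas are borrowed. The induction over critical scales comes from Gromov's proof of the Betti number theorem~\cite{Gro,Che}, of which Weiss~\cite{Weiss} gave a homotopical version. What we add is control of the size of the chain homotopies. Gluing local primitives of forms is a method of Weil~\cite{Weil}, used for eigenvalue bounds in~\cite{McG,CT,Man}, and recursions on the degree through local problems appear in~\cite{FW}. The use of minors of integer matrices is standard~\cite{Man,Sou}. Our examples rest on the link between small eigenvalues and the Euler class found in~\cite{CC00}.

Section~\ref{sec:setting} fixes the notation and the basic tools. Section~\ref{sec:main} defines the reconstruction and states its properties, the central one being Theorem~\ref{th:main}. Section~\ref{sec:prep} contains three preparatory lemmas, and Section~\ref{sec:proofs} contains the proofs. The Hodge Laplacian is treated in Section~\ref{sec:hodge}: the lower bound is Theorem~\ref{th:gap}, and its optimality is Theorem~\ref{th:sharp}.

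\section{Setting}\label{sec:setting}

\subsection{Geometric setting}

Throughout, $M$ is a closed, connected, smooth Riemannian manifold of dimension $n\ge2$ with $\sec\ge-1$. It need not be orientable. We write $d_y:=d(y,\cdot)$ for the distance to $y$, $B(x,r)$ for the \emph{closed} ball, and $E^r:=\{x: d(x,E)\le r\}$ for $E\subset M$. A set is $s$-separated if its distinct points are at distance at least $s$. As above, $\iota:=\min\{\inj(M),\frac12\}$, and $\cN$ is the least number of balls of radius $1$ covering $M$.

Unless stated otherwise, $C$ and $c$ denote positive constants that depend only on $n$ and may vary from line to line. Since $\iota\le\frac12$, any such constant is bounded by some $\iota^{-C}$.

\subsection{Comparison tools}

\begin{lemma}[Packing]\label{lem:packing}
If $0<s\le r\le2$, an $s$-separated subset of a ball of radius $r$ has at most $C(r/s)^n$ points. Moreover, $\Vol(M)\le C\cN$ and $\cN\le Ce^{(n-1)\diam(M)}$.
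\end{lemma}

\begin{proof}
These are the usual consequences of the Bishop--Gromov inequality~\cite{Pete}.
\end{proof}

\begin{lemma}[Charts]\label{lem:charts}
There is $c_0=c_0(n)\in(0,1)$ with the following property, where $r_0:=c_0\iota$. For every $x\in M$, there is a smooth, $2$-bi-Lipschitz embedding $\varphi_x$ of $\{v\in\R^n:|v|<r_0\}$ into $M$ with $\varphi_x(0)=x$. For $r\le r_0$, the open set $U(x,r):=\varphi_x(\{|v|<r\})$ satisfies
\[
B(x,r/3)\subset U(x,r)\subset B(x,2r).
\]
\end{lemma}

\begin{proof}
After multiplying the metric by $\iota^{-2}$, we have $\mathrm{Ric}\ge-(n-1)$ and $\inj\ge1$. By the theorem of Anderson and Cheeger~\cite{AC}, every ball of some radius $c(n)$ then carries harmonic coordinates in which the metric tensor lies between $\frac12$ and $2$ times the Euclidean one. Restrict the inverse of these coordinates to a Euclidean ball so small that minimal geodesics between points of its image stay in the coordinate domain, and scale back.
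\end{proof}

\begin{lemma}[Distance functions and gradient flows]\label{lem:flow}
\textup{(i)} For $x\ne y$ and a unit vector $v\in T_xM$, the one-sided directional derivative of $d_y$ is $d_y'(x;v)=\min_w(-\langle v,w\rangle)$, where $w$ runs over the unit initial vectors of the minimal geodesics from $x$ to $y$. Along unit-speed geodesics, in the sense of distributions, $d_y''\le\coth d_y$ away from $y$, and $(\frac12d_y^2)''\le d_y\coth d_y$.

\textup{(ii)} Let $\phi:M\to\R$ be $1$-Lipschitz with $\phi''\le2$ along all unit-speed geodesics. Set $|\nabla\phi|(x):=\max\{0,\sup_{|v|=1}\phi'(x;v)\}$. There are $e^{2t}$-Lipschitz maps $\Phi_t:M\to M$, $t\ge0$, with $\Phi_0=\mathrm{id}$, such that each curve $t\mapsto\Phi_t(x)$ is $1$-Lipschitz and $t\mapsto\phi(\Phi_t(x))$ has right derivative $|\nabla\phi|^2(\Phi_t(x))$.
\end{lemma}

\begin{proof}
Part (i) consists of the first variation formula and the Hessian comparison theorem~\cite{Pete}. In (ii), $\Phi_t$ is the gradient flow of the semiconcave function $\phi$; see~\cite[Sections~1.3, 2.1, 2.2]{Petr}.
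\end{proof}

\subsection{Small simplices and integer operators}

We work at the scale $\rho:=c_1\iota$, where $c_1=c_1(n)>0$ is small. The only requirements on $c_1$ are finitely many inequalities $C\rho\le r_0$ in which $C$ does not depend on $c_1$. We use them without further comment.

Give the standard simplex $\Delta^k\subset\R^{k+1}$ the distance $\frac12\|x-y\|_1$, so that its diameter is at most $1$. Every difference $x-y$ equals $\frac12\|x-y\|_1$ times a difference of two points of $\Delta^k$. Hence
\begin{equation}\label{eq:affine}
\text{the Lipschitz constant of an affine map on $\Delta^k$ is the diameter of its image.}
\end{equation}
Let $\Sigma_k$ be the set of $\rho$-Lipschitz maps $\Delta^k\to M$. Let $S_k$ be the free abelian group on $\Sigma_k$, with the $\ell^1$-norm $\|\cdot\|_1$ of the coefficients. These groups form a subcomplex of the singular chain complex. We say that a simplex meets, misses, or lies in a set if its image does, and that a chain lies in a set if all its simplices do.

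Let $C^k$ be the space of bounded real functions on $\Sigma_k$, with the norm $\|\cdot\|_\infty$ and the coboundary $\delta$. For $E\subset M$, set
\[
C^k(E):=\{u\in C^k: u(\sigma)=0\text{ whenever $\sigma$ misses }E\},\qquad Z^k(E):=C^k(E)\cap\ker\delta.
\]
These are the cochains on $E$ with a homogeneous boundary condition, extended by zero. Note that $\delta C^k(E)\subset C^{k+1}(E)$.

An \emph{integer operator} $G:C^k\to C^j$ is the transpose of a homomorphism $G':S_j\to S_k$ with $\|G\|:=\sup_{\sigma\in\Sigma_j}\|G'\sigma\|_1<\infty$. This number is the operator norm of $G$. Sums and products of integer operators are integer operators, and $\delta$ is one. We say that $G$ has \emph{propagation} at most $r$ if $GC^k(E)\subset C^j(E^r)$ for all $E\subset M$.

\begin{lemma}[Lipschitz homotopies]\label{lem:homotopy}
Let $\nb$ be an integer depending only on $n$. Let $U\subset M$ and $\ell\ge2$, and let $\Phi:U\times[0,1]\to M$ satisfy $\Phi(x,0)=x$ and
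\[
d(\Phi(x,t),\Phi(x',t'))\le\ell\,\big(d(x,x')+\rho|t-t'|\big).
\]
On the chains of $S_k$ lying in $U$, $0\le k\le\nb$, there are homomorphisms $f$ into $S_k$ and $H$ into $S_{k+1}$ such that
\[
\partial H+H\partial=I-f,\qquad \|H\sigma\|_1+\|f\sigma\|_1\le\ell^{C}.
\]
The chain $H\sigma$ lies in $\Phi(\im\sigma\times[0,1])$, and $f\sigma$ lies in $\Phi(\im\sigma\times\{1\})$.
\end{lemma}

\begin{proof}
We use three natural operators from singular homology~\cite[Section~2.1]{Hat}. They are the barycentric subdivision $\Sd$, the homotopy $\Theta$ with $\partial\Theta+\Theta\partial=I-\Sd$, and the prism operator $\mathcal P$, with values in the chains of $U\times[0,1]$ and with $\partial\mathcal P+\mathcal P\partial=i_{1\#}-i_{0\#}$. In degrees at most $\nb+1$, each of them replaces $\sigma$ by at most $C$ signed compositions of $\sigma$, or of $\sigma\times\mathrm{id}$, with affine maps.

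By~\eqref{eq:affine}, $\Theta$ does not increase Lipschitz constants, and $\Sd$ multiplies them by at most $\vartheta:=(\nb+1)/(\nb+2)$. The simplices of $\mathcal P\sigma$ are $2\rho$-Lipschitz for the distance $d(x,x')+\rho|t-t'|$. Let $m$ be the least integer with $2\ell\vartheta^m\le1$, so that $m\le C\log\ell$. Then
\[
f:=\Phi(\cdot,1)_\#\Sd^m,\qquad H:=\Theta\,(I+\Sd+\dots+\Sd^{m-1})-\Phi_\#\Sd^m\mathcal P
\]
produce only $\rho$-Lipschitz simplices and have norms at most $C^m$. The homotopy identity and the statements on the images follow from these formulas.
\end{proof}

\subsection{Simplicial approximation operator}

Let $V$ be a maximal $\rho$-separated subset of $M$. Let $K$ be the simplicial complex whose simplices are the subsets of $V$ of diameter at most $4\rho$. By Lemma~\ref{lem:packing}, each vertex belongs to at most $C$ simplices. We fix $\nb=\nb(n)\ge n+1$ such that $\dim K<\nb$, and we set
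\[
\Lambda:=2\cdot12^{\nb}.
\]
For each $x\in M$, choose $v(x)\in V$ with $d(x,v(x))\le\rho$. Denoting by $e_i$ the vertices of $\Delta^k$, the formula $\pi\sigma:=[v(\sigma(e_0)),\dots,v(\sigma(e_k))]$ defines a chain map from $S_*$ to the oriented chain complex $C_*(K;\Z)$.

\begin{lemma}[Simplicial approximation]\label{lem:approx}
There are a constant $A=A(n)\ge1$, a chain map $\gamma:C_*(K;\Z)\to S_*$ fixing the vertices, and homomorphisms $T':S_k\to S_{k+1}$, $0\le k\le\nb$, such that
\[
\partial T'+T'\partial=I-\gamma\pi,\qquad \|\gamma\tau\|_1\le C,\qquad \|T'\sigma\|_1\le C.
\]
The chain $\gamma\tau$ lies within distance $A\rho$ of each vertex of the simplex $\tau$ of $K$, and $T'\sigma$ lies within distance $A\rho$ of each point of $\im\sigma$.
\end{lemma}

\begin{proof}
(1) Let $z\in S_k$, $k\le\nb$, be a cycle lying in $B(x,a\rho)$, where $a\ge1$ and $3a\rho\le r_0$. If $k=0$, assume that its coefficients sum to zero. Apply Lemma~\ref{lem:homotopy} to $\Phi(y,t):=\varphi_x((1-t)\varphi_x^{-1}(y))$ on $U(x,3a\rho)$, with $\ell=6a$. Then $z=\partial Hz+fz$, and $fz$ is a reduced cycle in the one-point space $\{x\}$. So $fz$ vanishes if $k$ is even. If $k$ is odd, it is a multiple of the constant simplex and bounds the same multiple of the constant $(k+1)$-simplex. Thus $z$ bounds a chain of $S_{k+1}$ that lies in $B(x,6a\rho)$ and has norm at most $(6a)^C\|z\|_1$.

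(2) Proceed by induction on the degree. For one orientation of each simplex $\tau$ of positive dimension, let $\gamma\tau$ be the filling of the cycle $\gamma\partial\tau$ given by (1). Then let $T'\sigma$ be the filling of the cycle $\sigma-\gamma\pi\sigma-T'\partial\sigma$. Each induction has at most $\nb+1$ steps, so the values of $a$ and the norms stay bounded in terms of $n$.
\end{proof}

The transpose $T$ of $T'$ is an integer operator of norm at most $C$ and propagation at most $A\rho$. It satisfies
\begin{equation}\label{eq:T}
I-\delta T-T\delta=\pi^*\gamma^*\quad\text{on }C^k\ \ (k\le\nb),\qquad\quad \pi^*\gamma^*=0\quad\text{on }C^{\nb}.
\end{equation}

\section{Main results on integer reconstruction}\label{sec:main}

Our aim is an integer operator $h$ of polynomial norm such that $\delta hu=u$ for all cocycles $u$ in a subspace whose codimension does not depend on $\iota$. We first name the local version of this property.

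\begin{definition}[Solvers and good balls]\label{def:solver}
Let $E\subset F\subset M$. A \emph{solver from $E$ to $F$} is a family of integer operators $h_k:C^k\to C^{k-1}$, $1\le k\le\nb$, with $h_kC^k(E)\subset C^{k-1}(F)$. Its \emph{norm} is $\max_k\|h_k\|$, and its \emph{defect} is
\[
\max_k\ \rank\big((I-\delta h_k)|_{Z^k(E)}\big).
\]
For $b\ge1$, the ball $B(x,r)$ is \emph{$b$-good} if there is a solver from $B(x,r)$ to $B(x,10r)$ with norm at most $\iota^{-b}$ and defect at most $b$.
\end{definition}

\begin{definition}[Patchwise reconstruction]\label{def:rec}
Let $E\subset M$ and $A\rho\le t\le1/\Lambda$. Assume that $B(x,r)$ is $b$-good for all $x\in E$ and all $r\in[t,\Lambda t]$. Let $x_1,\dots,x_J$ be a maximal $t$-separated subset of $E$, and set $E_a:=E\cap B(x_a,t)$. Let $\chi_a$ be the multiplication by the indicator function of the simplices that meet $E_a$ and miss $E_1,\dots,E_{a-1}$. These integer operators form a partition of unity:
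\begin{equation}\label{eq:PU}
\chi_aC^k\subset C^k(E_a),\qquad \chi_a^2=\chi_a,\qquad\chi_a\chi_{a'}=0\ \ (a\ne a'),\qquad \sum_a\chi_a=I\ \text{ on }C^k(E).
\end{equation}
Set $t_k:=2\cdot12^{\nb-k}t$. Let $h_k^a$ be the operator of degree $k$ in a solver which shows that $B(x_a,t_k)$ is $b$-good. Starting from $h_{\nb+1}:=T$, define for $k=\nb,\nb-1,\dots,1$
\begin{equation}\label{eq:rec}
\Pi_k:=I-h_{k+1}\delta,\qquad h_k:=\sum_{a=1}^J h_k^a\,\Pi_k\,\chi_a.
\end{equation}
\end{definition}

In~\eqref{eq:rec}, $\chi_a$ cuts out a piece of the cochain, $\Pi_k$ makes this piece closed up to an error of small rank, and $h_k^a$ solves the local problem.

\begin{lemma}[Bounds on the reconstruction]\label{lem:glue}
The operators~\eqref{eq:rec} form a solver from $E$ to $E^{\Lambda t}$ with norm at most $\iota^{-Cb}$ and defect at most $CbJ$.
\end{lemma}

\begin{proof}
See Section~\ref{sec:proof-glue}.
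\end{proof}

\begin{lemma}[Local solvers at all scales]\label{lem:good}
There is $b_0=b_0(n)$ such that every ball $B(x,r)$ with $A\rho\le r\le\frac1{10}$ is $b_0$-good.
\end{lemma}

\begin{proof}
See Section~\ref{sec:proof-good}.
\end{proof}

These two lemmas lead to the global statement.

\begin{theorem}[Polynomial primitives]\label{th:main}
There is $C=C(n)$ such that the following holds.
\begin{enumerate}
\item[\textup{(a)}] There is a solver from $M$ to $M$ with norm at most $\iota^{-C}$ and defect at most $C\cN$.
\item[\textup{(b)}] For $1\le k\le\nb$, every $u\in\delta C^{k-1}$ can be written $u=\delta w$ with $\|w\|_\infty\le\iota^{-C\cN}\|u\|_\infty$.
\item[\textup{(c)}] For $0\le k\le n$, the torsion subgroup of $H_k(M;\Z)$ has order at most $\iota^{-C\cN}$.
\end{enumerate}
\end{theorem}

\begin{proof}
See Section~\ref{sec:proof-main}.
\end{proof}

\begin{remark}[Number of assembly steps]
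Each use of Lemma~\ref{lem:glue} multiplies $b$ by a constant. Using it at every scale between $\rho$ and $1$ would make the defect a power of $1/\iota$, and the bound in \textup{(b)} exponential. The proof of Lemma~\ref{lem:good} nests it only $C(n)$ times, and crosses all other scales by a gradient flow, which adds nothing to the defect.
\end{remark}

\begin{remark}[Role of the injectivity radius]
The injectivity radius enters only through Lemma~\ref{lem:charts}. Theorems~\ref{th:main} and~\ref{th:gap} hold for every $\iota\in(0,\frac12]$ for which such charts exist.
\end{remark}

\section{Preparatory results}\label{sec:prep}

We need three lemmas. The first two serve in the proof of Lemma~\ref{lem:good}, and the third in the proof of Theorem~\ref{th:main}.

Call $x\ne y$ \emph{critical for $y$} if $d_y'(x;v)\le\frac12$ for all unit vectors $v\in T_xM$. The usual definition has $0$ in place of $\frac12$; the margin will give the flow a definite speed. For $r>0$, let $\nu(y,r)$ be the supremum of the integers $m\ge0$ for which there are points $x_1,\dots,x_m$, critical for $y$, with
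\[
r\le d(y,x_i)\le1\quad(1\le i\le m),\qquad d(y,x_{i+1})\le\tfrac1{20}\,d(y,x_i)\quad(1\le i<m).
\]
The next statement is Gromov's lemma~\cite{Gro}, adapted to this notion.

\begin{lemma}[Number of critical scales]\label{lem:critical}
There is an integer $m_0=m_0(n)$ such that $\nu(y,r)<m_0$ for all $y$ and $r$.
\end{lemma}

\begin{proof}
Let $x$ be critical for $y$, and set $a:=d(y,x)$. Let $z$ be a point with $a':=d(y,z)\in[20a,1]$. On every minimal geodesic between $x$ and $y$, we have $d_z\ge0.95\,a'$, and hence $d_z''\le\coth(0.95\,a')\le2/a'$.

Let $\theta$ be the angle at $y$ between any two minimal geodesics to $x$ and to $z$. Expanding $d_z$ along the first one, Lemma~\ref{lem:flow}(i) gives
\[
d(z,x)\le a'-a\cos\theta+a^2/a'.
\]
Let $v$ be the initial vector of a minimal geodesic from $x$ to $z$. Since $x$ is critical for $y$, some minimal geodesic from $x$ to $y$ has an initial vector $w$ with $-\langle v,w\rangle\le\frac12$. Then $d_z'(x;w)\le\frac12$, and expanding $d_z$ along this geodesic gives
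\[
a'\le d(z,x)+a/2+a^2/a'.
\]
Adding the two inequalities yields $\cos\theta\le\frac12+2a/a'\le\frac35$.

Given $x_1,\dots,x_m$ as in the definition of $\nu$, choose a minimal geodesic from $y$ to each $x_i$. Their initial vectors have pairwise inner products at most $\frac35$. This bounds $m$ in terms of $n$.
\end{proof}

\begin{lemma}[Compression]\label{lem:compress}
Let $z\in M$ and $\rho\le s\le r\le\frac1{10}$. Assume that no point $x$ with $s<d(z,x)<10r$ is critical for $z$. For $1\le k\le\nb$, there are integer operators $h^{\rm c}_k:C^k\to C^{k-1}$ and $f_k:C^k\to C^k$, of norm at most $\iota^{-C}$, such that
\[
h^{\rm c}_kC^k(B(z,4r))\subset C^{k-1}(B(z,4r)),\qquad f_kC^k(B(z,4r))\subset C^k(B(z,s)),
\]
and $f_ku=u-\delta h^{\rm c}_ku$ whenever $\delta u=0$.
\end{lemma}

\begin{proof}
(1) Set $R:=10r\le1$ and $\phi:=\frac12\min\{d_z,R\}^2$. This function is $1$-Lipschitz. It satisfies $\phi''\le2$ along geodesics, because $d_z\coth d_z\le2$ near $B(z,R)$ and taking the minimum with a constant preserves the inequality. Let $\Phi_t$ be the flow from Lemma~\ref{lem:flow}(ii). The function $\phi$ does not decrease along it.

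Where $s<d_z<R$, we have $|\nabla\phi|\ge d_z/2$, that is, $|\nabla\phi|^2\ge\phi/2$. So $\phi$ grows at least like $e^{t/2}$ along a trajectory as long as the trajectory stays in this annulus. With $t_*:=4\log(R/s)$, it follows that
\begin{equation}\label{eq:push}
d_z(x)>4r\ \Rightarrow\ d_z(\Phi_t(x))>4r\ \ \forall t\ge0,\qquad\quad d_z(x)>s\ \Rightarrow\ d_z(\Phi_{t_*}(x))\ge R.
\end{equation}

(2) The homotopy $(x,t)\mapsto\Phi_{tt_*}(x)$ satisfies the assumptions of Lemma~\ref{lem:homotopy} with $U=M$ and $\ell=\max\{(R/s)^8,t_*/\rho\}\le\iota^{-C}$. Let $h_k^{\rm c}$ and $f_k$ be the transposes of the resulting maps $H$ and $f$. By~\eqref{eq:push}, the simplices of $H\sigma$ miss $B(z,4r)$ if $\sigma$ does, and the simplices of $f\sigma$ miss $B(z,4r)$ if $\sigma$ misses $B(z,s)$. This proves the two inclusions. The last claim is the transpose of $\partial H+H\partial=I-f$.
\end{proof}

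\begin{lemma}[Integer operators of finite rank]\label{lem:cramer}
Let $G:C^{k-1}\to C^k$ be an integer operator of finite rank $q\ge1$, the transpose of $G':S_k\to S_{k-1}$.
\begin{enumerate}
\item[\textup{(i)}] Every $y\in\im G$ can be written $y=Gw$ with $\|w\|_\infty\le q\|G\|^{q-1}\|y\|_\infty$.
\item[\textup{(ii)}] The group $\im G'$ has index at most $\|G\|^q$ in $Y:=\{z\in S_{k-1}: jz\in\im G'\text{ for some integer }j\ge1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
View $G$ as an integer matrix with rows $G'\sigma$, $\sigma\in\Sigma_k$. The rows are finitely supported, have $\ell^1$-norm at most $\|G\|$, and span a real vector space of dimension $q$. Choose $q$ rows and $q$ columns that form a nonsingular submatrix $G_0$. A determinant is bounded by the product of the $\ell^1$-norms of its rows. Hence $1\le|\det G_0|\le\|G\|^q$, and the entries of $G_0^{-1}$ are bounded by $\|G\|^{q-1}$.

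For (i), let $w$ be supported on the chosen columns and solve the $q$ chosen equations of $Gw=y$. The other rows are linear combinations of the chosen ones and $y\in\im G$, so the other equations hold too.

For (ii), the projection onto the chosen columns is injective on the row space. It maps $Y$ into $\Z^q$, and it maps $\im G'$ onto a group containing the rows of $G_0$. The index is thus at most $|\det G_0|$.
\end{proof}

\section{Proofs of the results of Section~\ref{sec:main}}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:glue}}\label{sec:proof-glue}

The $h_k$ are integer operators by construction. We estimate in turn their propagation, their norm, and their defect.

(1) Propagation. We show by descending induction that $h_{k+1}$ has propagation at most $t_k-t$ for $0\le k\le\nb$. For $k=\nb$, this holds because $A\rho\le t=t_{\nb}-t$. Assume it for some $k\ge1$. Then~\eqref{eq:PU} gives
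\begin{equation}\label{eq:supp}
\Pi_k\chi_aC^k\subset C^k(B(x_a,t_k)),\qquad h_k^a\Pi_k\chi_aC^k\subset C^{k-1}(B(x_a,10t_k)).
\end{equation}
If $u\in C^k(F)$ and $\chi_au\ne0$, some simplex meets both $F$ and $B(x_a,t)$. Thus $d(x_a,F)\le t+\rho\le2t$. So $h_k$ has propagation at most $2t+10t_k\le12t_k-t=t_{k-1}-t$. Since $t_0=\Lambda t$, the family is a solver from $E$ to $E^{\Lambda t}$.

(2) Norm. By Lemma~\ref{lem:packing}, a given simplex meets at most $C$ of the balls $B(x_a,10t_k)$. Together with~\eqref{eq:supp}, this gives
\[
\|h_k\|\le C\iota^{-b}\|\Pi_k\|\le C\iota^{-b}(1+\|h_{k+1}\|).
\]
After at most $\nb$ steps, we obtain $\|h_k\|\le\iota^{-Cb}$.

(3) Defect. By~\eqref{eq:PU}, the error on the patch $a$ is
\[
X_k^a:=(\Pi_k-\delta h_k)\chi_a=(I-\delta h_k^a)\,\Pi_k\chi_a.
\]
On the kernel of $\delta\Pi_k\chi_a$, the operator $\Pi_k\chi_a$ takes its values in $Z^k(B(x_a,t_k))$, where $I-\delta h_k^a$ has rank at most $b$. Therefore
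\begin{equation}\label{eq:rank1}
\rank X_k^a\le b+\rank(\delta\Pi_k\chi_a).
\end{equation}
For $k=\nb$, identity~\eqref{eq:T} gives $\Pi_{\nb}=\delta T$, so the last term vanishes. For $k<\nb$, we use $\Pi_{k+1}\delta=\delta$ and $\delta\chi_aC^k\subset C^{k+1}(E_a)$ to write
\[
\delta\Pi_k\chi_a=(I-\delta h_{k+1})\delta\chi_a=(\Pi_{k+1}-\delta h_{k+1})\delta\chi_a=\sum_{a'}X_{k+1}^{a'}\,\chi_{a'}\delta\chi_a.
\]
The operator $\chi_{a'}\delta\chi_a$ vanishes unless some simplex meets both $E_a$ and $E_{a'}$. This forces $d(x_a,x_{a'})\le3t$, which leaves at most $C$ indices $a'$. Hence~\eqref{eq:rank1} gives
\[
\max_a\rank X_k^a\le b+C\max_a\rank X_{k+1}^a,
\]
and so $\rank X_k^a\le Cb$ for all $k$ and $a$. Finally, if $u\in Z^k(E)$, then $\Pi_ku=u$ and $u-\delta h_ku=\sum_aX_k^au$. The defect is therefore at most $CbJ$.\qed

\subsection{Proof of Lemma~\ref{lem:good}}\label{sec:proof-good}

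We prove the following statement by descending induction on $m\in\{0,\dots,m_0\}$.
\begin{quote}
$(\mathrm I_m)$ There is $b_m=b_m(n)$ such that $B(x,r)$ is $b_m$-good whenever $A\rho\le r\le\frac1{10}$ and $\nu(y,200r)\ge m$ for all $y\in B(x,3r)$.
\end{quote}
The lemma is $(\mathrm I_0)$, and $(\mathrm I_{m_0})$ is vacuous by Lemma~\ref{lem:critical}. Assume $(\mathrm I_{m+1})$, and let $x$ and $r$ satisfy the conditions in $(\mathrm I_m)$. For $y\in M$, set
\[
s(y):=\sup\Big(\{A\rho\}\cup\{d(y,x'): x'\text{ is critical for }y,\ d(y,x')\le10r\}\Big).
\]
A critical point at distance at most $10r$ can be appended to any sequence counted by $\nu(y,200r)$. Hence
\begin{equation}\label{eq:onemore}
y\in B(x,3r)\ \text{ and }\ A\rho\le r'<s(y)\quad\Longrightarrow\quad\nu(y,r')\ge m+1.
\end{equation}

(1) We claim that there is $b'=b'(n,b_{m+1})$ such that $B(z,s)$ is $b'$-good whenever
\begin{equation}\label{eq:admissible}
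A\rho\le s\le r,\qquad B(z,2s)\subset B(x,3r),\qquad s(y)\ge s/100\quad\forall y\in B(z,2s).
\end{equation}
Set $t:=10^{-5}s/\Lambda$.

(1a) Suppose that $t<A\rho$, so that $s\le C\rho$. The operator $T$ is a solver from $B(z,s)$ to $B(z,2s)$ of norm at most $C$. By~\eqref{eq:T}, $u-\delta Tu=\pi^*\gamma^*u$ for $u\in Z^k(B(z,s))$. The cochain $\gamma^*u$ is supported on the simplices of $K$ whose vertices lie in $B(z,2s)$, and there are at most $C$ of these. So the defect is at most $C$.

(1b) Suppose that $t\ge A\rho$. Let $z'\in B(z,s)$ and $t'\in[t,\Lambda t]$. Then $B(z',3t')\subset B(z,2s)$, and every $y\in B(z',3t')$ satisfies $A\rho\le200t'\le s/500<s(y)$. By~\eqref{eq:onemore} and $(\mathrm I_{m+1})$, the ball $B(z',t')$ is $b_{m+1}$-good. We can thus apply Lemma~\ref{lem:glue} to $E=B(z,s)$, with $J\le C(s/t)^n\le C$ patches. Since $\Lambda t\le s$, the ball $B(z,s)$ is $Cb_{m+1}$-good. This proves the claim.

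(2) If $s(y)\ge r/100$ for all $y\in B(x,2r)$, then~\eqref{eq:admissible} holds for $(z,s)=(x,r)$, and $B(x,r)$ is $b'$-good.

(3) Otherwise, pick $y_0\in B(x,2r)$ with $s(y_0)<r/100$. As long as possible, pick $y_{j+1}\in B(y_j,2s(y_j))$ with $s(y_{j+1})<s(y_j)/100$. The process stops because $s(\cdot)\ge A\rho$. Let $z$ be the last point and $s:=s(z)$. Since $2\sum_js(y_j)\le r/40$, the pair $(z,s)$ satisfies~\eqref{eq:admissible}. Let $(h_k^z)$ be the solver from $B(z,s)$ to $B(z,10s)$ given by (1).

By the definition of $s(z)$, Lemma~\ref{lem:compress} applies to $z$, $s$ and $r$. Set
\[
h_k:=h_k^{\rm c}+h_k^zf_k.
\]
We have $B(x,r)\subset B(z,4r)$ and $B(z,10s)\subset B(z,4r)\subset B(x,10r)$. So $(h_k)$ is a solver from $B(x,r)$ to $B(x,10r)$, of norm at most $\iota^{-C-b'}$. If $u\in Z^k(B(x,r))$, then $f_ku=u-\delta h_k^{\rm c}u$ belongs to $Z^k(B(z,s))$, and
\[
u-\delta h_ku=(I-\delta h_k^z)f_ku.
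\]
The defect is thus at most $b'$. This proves $(\mathrm I_m)$ with $b_m:=b'+C$.\qed

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:proof-main}

(a) Take $E=M$ and $t=1/(10\Lambda)$ in Definition~\ref{def:rec}. We have $t\ge A\rho$ by the choice of $c_1$, and the required balls are $b_0$-good by Lemma~\ref{lem:good}. Lemma~\ref{lem:packing} gives $J\le C\cN$. The claim follows from Lemma~\ref{lem:glue}.

(b) With the solver from (a), set
\[
G:=(I-\delta h_k)\delta=\delta(I-h_k\delta):C^{k-1}\to C^k.
\]
This integer operator has norm at most $\iota^{-C}$ and rank at most $C\cN$. Let $u\in\delta C^{k-1}$. Then $u-\delta h_ku\in\im G$. By Lemma~\ref{lem:cramer}(i), it equals $Gw_1$ with $\|w_1\|_\infty\le\iota^{-C\cN}\|u\|_\infty$; if $G=0$, take $w_1=0$. Then $w:=h_ku+(I-h_k\delta)w_1$ satisfies $\delta w=u$ and the stated bound.

(c) Take $G$ as in (b), with $k+1$ in place of $k$. It is the transpose of $G'=\partial-\partial h'\partial:S_{k+1}\to S_k$, where $h_{k+1}$ is the transpose of $h'$. A torsion class in $H_k(M;\Z)$ is represented by a smooth singular cycle $z$ with $jz=\partial z_1$, for some $j\ge1$ and some smooth chain $z_1$. After repeated subdivision, $z\in S_k$ and $z_1\in S_{k+1}$. The cycle $z-\partial h'z$ represents the same class, and $j(z-\partial h'z)=G'z_1$.

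Every torsion class thus has a representative in the group $Y$ of Lemma~\ref{lem:cramer}(ii). Since $\im G'$ consists of boundaries, the number of torsion classes is at most $[Y:\im G']\le\iota^{-C\cN}$. If $G=0$, then $Y=0$ and there is no torsion.\qed

\section{Application to the Hodge Laplacian}\label{sec:hodge}

Let $\Omega^k$ be the space of smooth $k$-forms on $M$, and let $\Delta=dd^*+d^*d$. We transfer Theorem~\ref{th:main}(b) to forms, deduce the lower bound on $\lambda_k^+$, and then show that it is optimal.

\subsection{From cochains to forms}

Fix a smooth partition of unity $(\psi_a)_{a\in V}$ with $\psi_a\ge0$, $\operatorname{supp}\psi_a\subset B(a,2\rho)$, and $|d\psi_a|\le C/\rho$. A linear map $Q$ between spaces of forms has \emph{range} at most $r$ if $(Q\omega)(x)=0$ whenever $\omega$ vanishes on $B(x,r)$. For $p\in\{2,\infty\}$, we call $Q$ \emph{$p$-admissible} if it has range at most $C\rho$ and $\|Q\omega\|_{L^p}\le\iota^{-C}\|\omega\|_{L^p}$.

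\begin{lemma}[Local Helmholtz-type decomposition]\label{lem:helm}
Let $x\in M$ and $0<3r\le r_0$. There are linear maps $P=P_{x,r}:\Omega^k\to\Omega^{k-1}$, $k\ge1$, with
\[
\|P\omega\|_{L^p(M)}\le C\|\omega\|_{L^p(B(x,6r))}\qquad(p=2,\infty).
\]
On $B(x,r)$, we have $\omega=dP\omega+Pd\omega$ if $\omega$ has positive degree, and $\omega-Pd\omega$ is constant if $\omega$ is a function.
\end{lemma}

\begin{proof}
On a Euclidean ball, the averaged Poincar\'e operator of Iwaniec and Lutoborski~\cite[Section~4]{IL} preserves smoothness and satisfies these identities. It is bounded pointwise by $C\int|\omega(y)|\,|\cdot-\,y|^{1-n}\,dy$, which gives both norm bounds. Transport it to $U(x,3r)$ by $\varphi_x$. Then multiply the result by a smooth function with values in $[0,1]$ that is compactly supported in $U(x,3r)$ and equals $1$ near $B(x,r)$.
\end{proof}

\begin{lemma}[Homotopy to the identity]\label{lem:formhom}
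Let $Q:\Omega^k\to\Omega^k$, $0\le k\le n$, be $p$-admissible, with $dQ=Qd$ and $Q1=1$. There are $p$-admissible maps $H_k:\Omega^k\to\Omega^{k-1}$ such that $I-Q=dH_k+H_{k+1}d$ on $\Omega^k$.
\end{lemma}

\begin{proof}
Set $H_0:=0$. Suppose that $H_0,\dots,H_k$ have been constructed and that the identity holds in degrees below $k$. Set $Y_k:=I-Q-dH_k$. Then $Y_01=0$, and for $k\ge1$,
\[
Y_kd=d(I-Q-H_kd)=d\,dH_{k-1}=0.
\]
The map $Y_k$ has range at most some $\ell_k\le C\rho$. With $P_a:=P_{a,\ell_k+2\rho}$, define
\begin{equation}\label{eq:Hdef}
H_{k+1}\omega:=\sum_{a\in V}\psi_a\,Y_kP_a\omega.
\end{equation}
Let $\alpha\in\Omega^k$. On $B(a,\ell_k+2\rho)$, the form $P_ad\alpha$ differs from $\alpha$ by $dP_a\alpha$, or by a constant if $k=0$. Hence $\psi_aY_kP_ad\alpha=\psi_aY_k\alpha$. Summing over $a$ gives $H_{k+1}d=Y_k$, which is the identity in degree $k$.

It remains to prove the bounds. We show by induction that both $H_k$ and $Y_k$ are $p$-admissible; this is clear for $k=0$. Assume it for $k$. The balls $B(a,C\rho)$ have bounded overlap, so~\eqref{eq:Hdef} and Lemma~\ref{lem:helm} show that $H_{k+1}$ is $p$-admissible. Since $dY_k=(I-Q)d$, we have
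\[
dH_{k+1}\omega=\sum_{a\in V}d\psi_a\wedge Y_kP_a\omega+\sum_{a\in V}\psi_a\,(I-Q)\,dP_a\omega.
\]
The first sum is $p$-admissible. The second involves $dP_a$, which is why we arrange the induction slightly differently: we estimate everything in the graph norm $\|\omega\|_{p,d}:=\|\omega\|_{L^p}+\|d\omega\|_{L^p}$, and \emph{for the maps $H_k$ and $Y_k$, the norm bound in the definition of admissibility is understood with $\|\omega\|_{p,d}$ on the right-hand side}. Let us check that this closes the induction.

Take $\ell_k$ at least as large as the range of $Q$. We may also enlarge the radius in $P_a$ to $\ell_k+4\rho$, and multiply $P_a$ by a smooth cut-off $\zeta_a$ with $0\le\zeta_a\le1$ and $|d\zeta_a|\le C/\rho$, supported in $B(a,\ell_k+4\rho)$ and equal to $1$ on $B(a,\ell_k+3\rho)$. The identity $H_{k+1}d=Y_k$ is unaffected. With this choice,
\[
d(\zeta_aP_a\omega)=d\zeta_a\wedge P_a\omega+\zeta_a(\omega-P_ad\omega),
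\]
so that $\|\zeta_aP_a\omega\|_{p,d}\le\iota^{-C}\big(\|\omega\|_{L^p(B(a,C\rho))}+\|d\omega\|_{L^p(B(a,C\rho))}\big)$. The bound $\|Y_k\alpha\|_{L^p}\le\iota^{-C}\|\alpha\|_{p,d}$, the two formulas above, and the bounded overlap now give
\[
\|H_{k+1}\omega\|_{L^p}+\|dH_{k+1}\omega\|_{L^p}\le\iota^{-C}\|\omega\|_{p,d}.
\]
This yields the same bound for $Y_{k+1}$ and completes the induction.
\end{proof}

We apply Lemma~\ref{lem:formhom} only to closed forms, for which the graph norm is the $L^p$-norm. It then reads
\begin{equation}\label{eq:closed}
d\omega=0\quad\Longrightarrow\quad\omega-Q\omega=d\beta\ \text{ for some smooth $\beta$ with }\ \|\beta\|_{L^p}\le\iota^{-C}\|\omega\|_{L^p}.
\end{equation}

For a real $k$-cochain $u$ on $K$, viewed as an alternating function of $k+1$ vertices, set
\[
Wu:=\sum_{a_0,\dots,a_k\in V}u(a_0,\dots,a_k)\,\psi_{a_0}\,d\psi_{a_1}\wedge\dots\wedge d\psi_{a_k}.
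\]
At a given point, only the vertices within distance $2\rho$ contribute, and they span a simplex of $K$. The identities $\sum_a\psi_a=1$ and $\sum_ad\psi_a=0$ give $W1=1$ and $W\delta=dW$.

Let $R:\Omega^k\to C^k$ be integration over simplices. Then $\|R\omega\|_\infty\le C\|\omega\|_{L^\infty}$, and $Rd=\delta R$ by Stokes' theorem for Lipschitz simplices.

\begin{lemma}[Two commuting operators]\label{lem:Q}
The operator $Q_\infty:=W\gamma^*R$ is $\infty$-admissible. There is also a $2$-admissible operator $Q_2$ with $\|Q_2\omega\|_{L^\infty}\le\iota^{-C}\|\omega\|_{L^2}$. Both commute with $d$ and fix the constant function $1$.
\end{lemma}

\begin{proof}
The claims on $Q_\infty$ follow from Lemma~\ref{lem:approx} and the properties of $W$ and $R$.

For $Q_2$, we construct linear maps $L_k$ from $\Omega^k$ to the real $k$-cochains on $K$ such that
\[
L_kd=\delta L_{k-1},\qquad |(L_k\omega)(\tau)|\le\iota^{-C}\|\omega\|_{L^2(B(a_\tau,C\rho))},
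\]
where $a_\tau$ is a vertex of $\tau$ chosen independently of the orientation. Let $(L_0\omega)(a)$ be the mean of $\omega$ over $B(a,\rho)$. This ball has volume at least $c\rho^n$ by Lemma~\ref{lem:charts}.

Given $L_{k-1}$, choose $r\le C\rho$ such that $(L_{k-1}\alpha)(\partial\tau)$ depends only on the restriction of $\alpha$ to $B(a_\tau,r)$. Set
\[
(L_k\omega)(\tau):=(L_{k-1}P_{a_\tau,r}\omega)(\partial\tau).
\]
The bound follows from Lemma~\ref{lem:helm}. The map $\delta L_{k-1}$ annihilates exact forms if $k\ge2$, and constants if $k=1$. So Lemma~\ref{lem:helm} also gives $L_kd=\delta L_{k-1}$. The operator $Q_2:=WL_k$ has the required properties, again by bounded overlap.
\end{proof}

\subsection{Lower bound on the spectral gap}

\begin{theorem}[Polynomial spectral gap]\label{th:gap}
There is $C=C(n)$ such that the following holds on every closed, connected Riemannian $n$-manifold with $\sec\ge-1$. For $p\in\{2,\infty\}$, every smooth exact form $\omega$ has a smooth primitive $\beta$ with
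\begin{equation}\label{eq:poincare}
\|\beta\|_{L^p}\le\iota^{-C\cN}\|\omega\|_{L^p}.
\end{equation}
Moreover, $\lambda_k^+(M)\ge\iota^{\,C\cN}$ for $0\le k\le n$.
\end{theorem}

\begin{proof}
(1) Let $p=\infty$. Since $\omega$ is exact, $R\omega$ is the coboundary of a bounded cochain. Theorem~\ref{th:main}(b) gives $R\omega=\delta w$ with $\|w\|_\infty\le\iota^{-C\cN}\|\omega\|_{L^\infty}$. Then $Q_\infty\omega=dW\gamma^*w$, and $\|W\gamma^*w\|_{L^\infty}\le\iota^{-C}\|w\|_\infty$. Adding the primitive of $\omega-Q_\infty\omega$ given by~\eqref{eq:closed} proves~\eqref{eq:poincare}.

(2) Let $p=2$. The form $Q_2\omega$ is exact. By (1) and Lemma~\ref{lem:Q}, it has a primitive $\beta_1$ with $\|\beta_1\|_{L^\infty}\le\iota^{-C\cN}\|\omega\|_{L^2}$. Since $\Vol(M)\le C\cN$, the norm $\|\beta_1\|_{L^2}$ obeys a bound of the same form. Add the primitive of $\omega-Q_2\omega$ given by~\eqref{eq:closed}.

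(3) A positive eigenvalue $\lambda$ of $\Delta$ has an eigenform that is exact or coexact. Applying $d$ in the second case, we obtain an exact eigenform $\omega\ne0$, for which $\|d^*\omega\|_{L^2}^2=\lambda\|\omega\|_{L^2}^2$. With $\beta$ from (2),
\[
\|\omega\|_{L^2}^2=(\beta,d^*\omega)_{L^2}\le\iota^{-C\cN}\lambda^{1/2}\|\omega\|_{L^2}^2.\qedhere
\]
\end{proof}

\begin{corollary}[Collapse with bounded curvature]\label{cor:vol}
If $|\sec|\le1$ and $\diam(M)\le D$, then, with $\alpha:=Ce^{(n-1)D}$,
\[
\lambda_k^+(M)\ge\big(c\,e^{-(n-1)D}\Vol(M)\big)^{\alpha}\qquad(0\le k\le n).
\]
The order of the torsion subgroup of $H_k(M;\Z)$ is at most the reciprocal of the right-hand side.
\end{corollary}

\begin{proof}
By Klingenberg's lemma~\cite{Pete}, $\inj(M)$ is at least the smaller of $\pi$ and half the length of a shortest closed geodesic. By~\cite{HK}, this length is at least $c\Vol(M)/\sinh^{n-1}D$. Since $\Vol(M)\le Ce^{(n-1)D}$, we obtain
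\begin{equation}\label{eq:injvol}
\iota\ge c\,e^{-(n-1)D}\Vol(M).
\end{equation}
Now use Theorems~\ref{th:gap} and~\ref{th:main}(c), together with $\cN\le Ce^{(n-1)D}$.
\end{proof}

\begin{remark}[Nonnegative curvature]
If $\sec\ge0$, we may rescale $M$ to have diameter $1$, so that $\cN=1$. With $D=\diam(M)$, Theorem~\ref{th:gap} then reads $\lambda_k^+(M)\,D^2\ge(\inj(M)/2D)^{C(n)}$. In this case, the exponent depends only on the dimension.
\end{remark}

\subsection{Optimality of the exponent}

The examples are circle bundles whose Euler class acts on cohomology through a bidiagonal integer matrix with a very large inverse.

\begin{proposition}[Circle bundles]\label{prop:bundle}
Let $g\ge2$, and let $X$ be a closed, connected, oriented Riemannian $4$-manifold with $|\sec|\le\frac12$. Let $\alpha_1,\dots,\alpha_g,\beta_1,\dots,\beta_g\in H_1(X;\Z)$ be linearly independent over $\R$. Assume that, for $1\le i,j\le g$ with $j\in\{i,i+1\}$, there is a map $T_{ij}:S^1\times S^1\to X$ whose two circles represent $\alpha_i$ and $\beta_j$.

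Then there are principal circle bundles $M_\mu\to X$, $\mu=1,2,\dots$, with metrics such that $|\sec|\le1$, the projections are Riemannian submersions, and the fibers are closed geodesics of length $\eps_\mu\le\frac12$, where $\eps_\mu\to0$. Moreover,
\[
\max\{\lambda_2^+(M_\mu),\lambda_3^+(M_\mu)\}\le C_X\,\eps_\mu^{2g},
\]
with $C_X$ independent of $\mu$.
\end{proposition}

\begin{proof}
In this proof, constants may depend on $X$ and the given classes, but not on $\mu$.

(1) The metric. Let $e_\mu\in H^2(X;\Z)$ be Poincar\'e dual to
\[
\sum_{i\le g}[T_{ii}]-\mu\sum_{i<g}[T_{i,i+1}]=:\sum_{i,j}U_{ij}[T_{ij}].
\]
The matrix $U$ belongs to $SL_g(\Z)$. The class $e_\mu$ is represented by $F=F_0-\mu F_1$, for two fixed closed $2$-forms $F_0$ and $F_1$. Let $\varpi:M_\mu\to X$ be the circle bundle with Euler class $e_\mu$. Let $\theta$ be a connection form with period $1$ on the fibers and $d\theta=\varpi^*F$; the sign convention for the Euler class plays no role.

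Give $M_\mu$ the pulled-back metric of $X$ plus $\eps^2\theta\otimes\theta$, where $\eps=\eps_\mu:=\kappa/\mu$. The fibers are closed geodesics of length $\eps$. By O'Neill's formulas~\cite[Chapter~9]{Besse}, in an adapted orthonormal frame the curvature tensor differs from that of $X\times\R$ by $O(\eps^2|F|^2+\eps|\nabla F|)$. This is $O(\kappa)$ for $\kappa\le1$. We fix $\kappa\le\frac12$ so small that $|\sec|\le1$ for all $\mu$.

(2) The Euler class. For a closed $1$-form $a$ on $X$, write $a(\alpha_i)$ and $a(\beta_j)$ for its periods. For closed $1$-forms $a$ and $a'$, we have
\begin{equation}\label{eq:cup}
\int_XF\wedge a\wedge a'=\sum_{i,j}U_{ij}\big(a(\alpha_i)\,a'(\beta_j)-a(\beta_j)\,a'(\alpha_i)\big).
\end{equation}
The $2g$ periods of $a'$ can be prescribed freely, and $U$ is invertible. Hence, if $F\wedge a$ is exact, all $2g$ periods of $a$ vanish.

Now choose $a$ with $a(\alpha_i)=0$ and $a(\beta_j)=\mu^{1-j}$ for all $i$ and $j$. The right-hand side of~\eqref{eq:cup} reduces to $-\mu^{1-g}a'(\alpha_g)$. Write $F\wedge a=\eta+d\xi$ with $\eta$ harmonic. Taking $a'=*\eta$ gives $\|\eta\|_{L^2(X)}\le C\mu^{1-g}$.

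(3) The test form. Set $\omega:=\theta\wedge\varpi^*a-\varpi^*\xi$. Then $d\omega=\varpi^*\eta$, so that
\[
\|d\omega\|_{L^2(M_\mu)}^2\le C\eps\,\mu^{2-2g}.
\]
Let $\varpi_*$ denote integration over the fibers, with the sign for which $\varpi_*\omega=a$. Let $\zeta$ be any smooth closed $2$-form on $M_\mu$. Then $\varpi_*\zeta$ is closed, and $F\wedge\varpi_*\zeta$ is exact by the Gysin sequence. By (2), the closed form $\varpi_*(\omega-\zeta)$ has period $1$ on $\beta_1$, so its $L^2$-norm is bounded from below. The Cauchy--Schwarz inequality on the fibers gives
\[
c\le\|\varpi_*(\omega-\zeta)\|_{L^2(X)}^2\le\eps\,\|\omega-\zeta\|_{L^2(M_\mu)}^2.
\]
Take for $\zeta$ the closed part of $\omega$ in the Hodge decomposition. Then $\omega-\zeta$ is a nonzero coexact form whose Rayleigh quotient is at most $C\eps^2\mu^{2-2g}\le C\eps^{2g}$. This bounds the least eigenvalue on coexact $2$-forms. That eigenvalue is positive, and it is also an eigenvalue on exact $3$-forms.
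\end{proof}

\begin{theorem}[Optimality]\label{th:sharp}
Let $n\ge5$. For every integer $g\ge2$, there is a sequence of closed, connected Riemannian $n$-manifolds $M_\mu$ with $|\sec|\le1$, bounded diameter, and $\Vol(M_\mu)\to0$, such that
\[
\lambda_k^+(M_\mu)\le C_g\min\{\iota(M_\mu),\Vol(M_\mu)\}^{2g}\qquad(2\le k\le n-2),
\]
with $C_g$ independent of $\mu$. One can arrange either of the following additional properties:
\begin{enumerate}
\item[\textup{(a)}] $\cN(M_\mu)\le C(n)\,g$ and $\diam(M_\mu)\le C(n)\log g$;
\item[\textup{(b)}] all the $M_\mu$ are diffeomorphic.
\end{enumerate}
\end{theorem}

\begin{proof}
We apply Proposition~\ref{prop:bundle}. If $n>5$, we then take the product with a fixed flat torus of dimension $n-5$ and diameter at most $\frac14$. Wedging eigenforms of degrees $2$ and $3$ with parallel forms on the torus covers the degrees $2\le k\le n-2$. The volume is proportional to $\eps_\mu$, and $\iota(M_\mu)\ge c_g\eps_\mu$ by~\eqref{eq:injvol}. It remains to choose $X$.

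(a) Let $\Gamma:=\langle x,s,t\mid[x,txt^{-1}]\rangle$.As for any finitely presented group, there is a closed, oriented, smooth $4$-manifold $X_0$ with fundamental group $\Gamma$. Give it a metric with $|\sec|\le\frac12$. Let $\Gamma$ act on $\Z/(2g+1)$ on the right by
\[
j\cdot x=j,\qquad j\cdot t=j+1,\qquad j\cdot s=2j.
\]
Let $X\to X_0$ be the corresponding connected Riemannian covering of degree $2g+1$.

The loop $x$ lifts to a loop $x_j$ at each point $j$ of the fiber. The lift of $txt^{-1}$ at $j$ commutes with $x_j$ and is homologous to $x_{j+1}$. So there is a map of the torus whose circles represent $[x_j]$ and $[x_{j+1}]$. The group $H_1(X;\Z)$ equals the first homology of the corresponding covering of the presentation complex of $\Gamma$. In that covering, every $2$-cell has zero cellular boundary and the $x_j$ are distinct loop edges. The classes $[x_j]$ are therefore linearly independent. We take $\beta_i:=[x_{2i-1}]$ and $\alpha_i:=[x_{2i}]$.

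By binary expansion, every $j$ is reached from $0$ by a word in $s$ and $t$ of length at most $C\log g$. Hence $\diam(X)\le C\log g$. Lifting a $\frac14$-net of $X_0$ shows that $Cg$ balls of radius $\frac14$ cover $X$. Since $\eps_\mu\le\frac12$, both bounds in (a) follow.

(b) Let $X:=\mathcal S\times\mathcal S$, where $\mathcal S$ is the closed oriented surface of genus $g$, with any metric such that $|\sec|\le\frac12$. Let $z_1,\dots,z_g$ be the first half of a symplectic basis of $H_1(\mathcal S;\Z)$. Take $\alpha_i:=z_i\times\mathrm{pt}$, $\beta_j:=\mathrm{pt}\times z_j$, and product tori with $[T_{ij}]=z_i\times z_j$.

The matrix $\operatorname{diag}(U,U^{-\mathsf T})$ is integral and symplectic. It is therefore induced by an orientation-preserving diffeomorphism $f_\mu$ of $\mathcal S$~\cite[Theorem~6.4]{FM}. The map $f_\mu\times\mathrm{id}$ sends $\sum_jz_j\times z_j$ to $\sum_{i,j}U_{ij}\,z_i\times z_j$. Thus it pulls $e_\mu$ back to a class independent of $\mu$, and the total spaces $M_\mu$ are all diffeomorphic.
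\end{proof}

\begin{remark}[Best exponent]
Let $\alpha(n,D)$ be the infimum of the exponents $\alpha$ such that $\min_k\lambda_k^+(M)/\Vol(M)^\alpha$ is bounded away from zero over all closed, connected $n$-manifolds with $|\sec|\le1$ and $\diam(M)\le D$. For $n\ge5$ and large $D$, Corollary~\ref{cor:vol} and Theorem~\ref{th:sharp}\textup{(a)} give
\[
e^{cD}\le\alpha(n,D)\le Ce^{(n-1)D}.
\]
Our lower bounds on $\lambda_k^+$ hold in all dimensions and degrees. We do not claim that their exponents are optimal when $n\le4$ or $k\in\{0,1,n-1,n\}$.
\end{remark}

\end{document}
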